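# Entropy, diameter and finiteness in nonpositive curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Bishop–Gromov inequality for cocompact CAT(0) spaces that involves only the dimension, the entropy and the diameter of the quotient. No lower curvature bound, packing condition or hyperbolicity is assumed. We deduce that only finitely many torsion-free groups act geometrically on CAT(0) spaces for which these three quantities are bounded. In particular, there are finitely many closed nonpositively curved $n$-manifolds with $\operatorname{Ent}\cdot\operatorname{diam}\le H$, up to diffeomorphism if $n\ne4$ and up to homotopy equivalence if $n=4$. This answers a question of Cerocchi and Sambusetti in each dimension. We also obtain Gromov–Hausdorff precompactness, and a gap theorem: if $\operatorname{Ent}\cdot\operatorname{diam}$ is below a dimensional constant, the manifold is flat.

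## 1. Introduction

Throughout, $X$ is a proper CAT(0) space. Its dimension is the supremum of the topological dimensions of its compact subsets. An isometric action of a group $\Gamma$ on $X$ is *geometric* if it is cocompact and all the sets
$$\Sigma_r(x)=\{g\in\Gamma: d(x,gx)\le r\}$$
are finite. Its *codiameter* is $\operatorname{diam}(\Gamma\backslash X)$. Put
$$\beta_x(r)=|\Sigma_r(x)|,\qquad \operatorname{Ent}(X)=\limsup_{r\to\infty}\frac1r\log\beta_x(r).$$
The entropy is finite and depends only on $X$. If $X$ is the universal cover of a closed nonpositively curved manifold $M$, it is the volume entropy $\operatorname{Ent}(M)$, which equals the topological entropy of the geodesic flow [Ma].

The space $X$ is *$(P_0,r_0)$-packed* if every closed ball of radius $3r_0$ contains at most $P_0$ points at mutual distances greater than $2r_0$. It is *geodesically complete* if every geodesic segment extends to a line.

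### Previous results

Gromov announced, and Buyalo proved, that closed $n$-manifolds with $-1\le\sec\le0$ and bounded diameter have finitely many topological types; see [CS3] for the history. A lower curvature bound gives an upper bound on entropy. Several works try to use only this asymptotic consequence, or some other weak substitute for the curvature bound. Each needs an additional hypothesis.

* **Hyperbolicity.** Besson, Courtois, Gallot and Sambusetti [BCGS1, Theorem 5.1] proved a Bishop–Gromov inequality from an entropy bound for $\delta$-hyperbolic spaces of codiameter $D$, at scales at least $10(D+\delta)$. They deduced finiteness of torsion-free groups when entropy, $D$ and $\delta$ are all bounded [BCGS2].

* **Splittings.** Cerocchi and Sambusetti [CeS, Corollary 5] proved finiteness under entropy and diameter bounds for nonpositively curved manifolds that have a "negatively curved splitting". They call it "a challenging open question" whether this extends to "all closed, negatively curved manifolds" with bounded entropy and diameter.

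* **Packing.** Cavallucci and Sambusetti [CS3] proved finiteness for groups acting geometrically, with bounded codiameter and with a free orbit, on geodesically complete $(P_0,r_0)$-packed CAT(0) spaces. They also proved a splitting theorem for collapsed actions [CS3] and an entropy gap [CS4]. All the constants depend on $P_0$ and $r_0$. For these spaces, packing bounds both the dimension and the entropy.

### New results

We show that in bounded dimension none of these additional hypotheses is needed. Set $\kappa_n=32(n+1)^2$.

**Theorem A (Bishop–Gromov inequality).** *For each $n\ge1$ there is an explicit constant $C_n$ with the following property. Let $\Gamma$ act geometrically on a CAT(0) space $X$ of dimension at most $n$, with codiameter at most $D$, where $D>0$. Then for all $x\in X$ and all $R\ge r\ge\kappa_nD$,*
$$\frac{\beta_x(R)}{\beta_x(r)}\le\Big(\frac{2R}{r}\Big)^{C_n}e^{C_n\operatorname{Ent}(X)R}.$$

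Thus the growth rate at infinity controls the growth at every scale above a fixed multiple of the diameter.

**Theorem B (Precompactness).** *Consider a family of geodesically complete CAT(0) spaces, each admitting a geometric action of codiameter at most $D$. The following are equivalent.*

1. *The dimensions and entropies are uniformly bounded.*
2. *There are $P_0,r_0$ such that all the spaces are $(P_0,r_0)$-packed.*
3. *The family is precompact in the pointed Gromov–Hausdorff topology.*

The new implication is (1)$\Rightarrow$(2). It makes the theory of convergence and collapse in [CS3, CS4] available under an entropy bound.

**Theorem C (Finiteness).** *Fix $n,H,b$. Up to isomorphism, only finitely many groups $\Gamma$ admit a geometric action on a CAT(0) space $X$ such that*
$$\dim X\le n,\qquad \operatorname{Ent}(X)\cdot\operatorname{diam}(\Gamma\backslash X)\le H,$$
*and at least one of the following holds:*

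* *(a) every finite subgroup of $\Gamma$ has order at most $b$;*
* *(b) $X$ is geodesically complete and some point has trivial stabilizer.*

Case (a) covers all torsion-free CAT(0) groups and does not require geodesic completeness. Case (b) contains the finiteness theorem of [CS3]. It also covers the fundamental groups of closed nonpositively curved Riemannian orbifolds.

**Theorem D (Gap and splitting).** *There are constants $\delta_n>0$ and $\sigma(n,H)>0$ such that the following hold for every action as in Theorem A.*

1. *If $\operatorname{Ent}(X)D\le\delta_n$, then $\Gamma$ is virtually abelian. If $X$ is also geodesically complete, it is a Euclidean space.*
2. *Suppose that $\operatorname{Ent}(X)D\le H$ and that an element of infinite order moves some point by at most $\sigma(n,H)D$. Then $X$ contains a $\Gamma$-invariant closed convex subset isometric to $\mathbb R^l\times Y$ with $l\ge1$. If $X$ is geodesically complete, this subset is $X$.*

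**Corollary E.** *Let $\mathcal M(n,H)$ be the class of closed connected Riemannian $n$-manifolds with $\sec\le0$, diameter $1$ and entropy at most $H$.*

1. *It contains finitely many homotopy types, and finitely many diffeomorphism types if $n\neq4$.*
2. *It is Gromov–Hausdorff precompact, and its members have uniformly bounded volume.*
3. *The members whose universal cover has no Euclidean factor have injectivity radius at least $\sigma(n,H)/2$.*
4. *If $H\le\delta_n$, all its members are flat.*

Part (1) answers the question of [CeS] in each fixed dimension, and it does so for nonpositive as well as negative curvature. That question is phrased without fixing the dimension. We do not decide whether $\operatorname{Ent}\cdot\operatorname{diam}$ bounds the dimension of a negatively curved manifold.

No hypothesis of Theorem C can simply be dropped. Flat tori show that the dimension bound is needed, and surface groups show that the entropy bound is needed. The tree lattices of [BK] show that some condition on torsion is needed. Three-dimensional nilmanifolds, which have zero entropy, show that the curvature condition is needed.

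### The idea

For $s>\operatorname{Ent}(X)$, choose an orbit point $go$ at random with probability proportional to $e^{-s\,d(o,go)}$. Theorem A follows if, for some controlled $s$, this point has a definite probability of lying near $o$.

We sample one point for each of many well-separated values of $s$. If the samples are all far from $o$, a change of variables shows that their pairwise angles at $o$ are unlikely to exceed $\pi/2$ by much. In finite dimension, Jung's theorem then gives a point that is closer than $o$ to all of them. This contradicts a law of large numbers, because $o$ is an approximate median of each distribution.

These measures go back to Patterson and are central to the barycenter method of Besson, Courtois and Gallot. The principle that invariance forces flatness in CAT(0) spaces comes from [AB] and [Iz]. In Sections 4 and 5 we follow [CS3], which builds on work of Caprace and Monod, in describing collapse by a commensurated abelian subgroup.

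## 2. Proof of Theorem A

We use two facts. The first is the CAT(0) inequality: if $z_\tau$, $\tau\in[0,1]$, is a geodesic of constant speed, then
$$d(p,z_\tau)^2\le(1-\tau)d(p,z_0)^2+\tau d(p,z_1)^2-\tau(1-\tau)d(z_0,z_1)^2.\tag{1}$$
The second is due to Caprace and Lytchak, building on work of Lang and Schroeder.

**Jung's theorem** [CL, Theorem 1.3]. *If $\dim X\le n$, every bounded set $Z\subset X$ lies in a closed ball of radius $\sqrt{\frac{n}{2(n+1)}}\operatorname{diam}Z$.*

Fix $o\in X$. Write $|g|=d(o,go)$, $\beta=\beta_o$ and $h=\operatorname{Ent}(X)$. Set
$$\varepsilon=\frac1{2n+2},\qquad k=\frac{64}{\varepsilon^2},\qquad Q=\frac{16}{\varepsilon^2},$$
and fix $r\ge\kappa_nD=8D/\varepsilon^2$. For $s>h$ define
$$P(s)=\sum_{g\in\Gamma}e^{-s|g|}<\infty,\qquad \mu_s(g)=\frac{e^{-s|g|}}{P(s)}.$$
The probability measure $\mu_s$ is invariant under inversion. For $g\in\Gamma$ put
$$f_g(z)=d(z,go)-|g|.$$
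This function is convex, $1$-Lipschitz, and vanishes at $o$.

**Lemma 1.** *Let $g$ have law $\mu_s$. For all $z\in X$ and $u\geq 0$,*
$$\mathbb E f_g(z)\ge-D,\qquad \mathbb P\big(f_g(z)\le-u\big)\le e^{s(D-u)}.$$

*Proof.* Choose $\gamma\in\Gamma$ with $d(z,\gamma o)\le D$. Then
$$\mathbb E\,e^{-sf_g(z)}=\frac1{P(s)}\sum_g e^{-s\,d(z,go)}\le\frac{e^{sD}}{P(s)}\sum_ge^{-s|\gamma^{-1}g|}=e^{sD}.$$
Apply Jensen's inequality and Markov's inequality. ∎

The next lemma says that samples at separated scales rarely form a definitely obtuse angle.

**Lemma 2.** *Suppose $h<s'\le s/Q$. Let $g$ and $\gamma$ be independent, with laws $\mu_s$ and $\mu_{s'}$. Then*
$$\mathbb P\Big(|g|>r\ \text{ and }\ d(go,\gamma o)>|\gamma|+\varepsilon|g|\Big)\le\frac1{4s'r}.$$

*Proof.* For $R\ge r$ let
$$\Omega_R=\{(g,\gamma):R<|g|\le2R,\ \ d(go,\gamma o)>|\gamma|+\varepsilon|g|\}.$$
Consider the involution $(g,\gamma)\mapsto(a,b)=(g^{-1},g^{-1}\gamma)$ of $\Gamma\times\Gamma$. It satisfies
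$$|a|=|g|,\qquad |b|=d(go,\gamma o),\qquad d(ao,bo)=|\gamma|.$$
Hence it maps $\Omega_R$ onto
$$\Omega_R'=\{(a,b):R<|a|\le2R,\ \ d(ao,bo)<|b|-\varepsilon|a|\}.$$
On $\Omega_R$ we have $\mu_s(g)=\mu_s(a)$ and $|b|\le|\gamma|+2R$. Therefore
$$(\mu_s\otimes\mu_{s'})(\Omega_R)\le e^{2s'R}\,(\mu_s\otimes\mu_{s'})(\Omega'_R).\tag{2}$$

Fix an element $b$ that occurs in $\Omega_R'$. Then $|b|>\varepsilon R$. Let $z$ be the point of $[o,bo]$ at distance $t=\varepsilon R$ from $o$; it depends only on $b$ and $R$. For every $a$ with $(a,b)\in\Omega_R'$, inequality (1) gives
$$\begin{aligned}
d(z,ao)^2&\le|a|^2+t^2+\frac t{|b|}\Big(d(ao,bo)^2-|a|^2-|b|^2\Big)\\
&\le|a|^2+t^2-2\varepsilon t|a|\\
&\le|a|^2-\varepsilon t|a|,
\end{aligned}$$
where the last step uses $t\le\varepsilon|a|$. So $f_a(z)\le-\varepsilon t/2=-\varepsilon^2R/2$. By Lemma 1, the set of such $a$ has $\mu_s$-measure at most $e^{sD-\varepsilon^2sR/2}$.

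Average over $b$ and apply (2). Since $s'\le\varepsilon^2s/16$ and $D\le\varepsilon^2R/8$, we get
$$(\mu_s\otimes\mu_{s'})(\Omega_R)\le e^{2s'R+sD-\varepsilon^2sR/2}\le e^{-\varepsilon^2sR/4}\le e^{-4s'R}.$$
Now sum over $R=2^jr$, $j\geq0$, using $\sum_{j\ge0}e^{-2^jx}\le\sum_{j\ge1}e^{-jx}\le1/x$. ∎

In the other direction, the dimension bound makes some obtuse angle likely if all the samples are far from $o$.

**Lemma 3.** *Let $g_1,\dots,g_k$ be independent, with laws $\mu_{s_1},\dots,\mu_{s_k}$, where all $s_i>h$. Let $\Omega$ be the event that*
$$|g_i|>r\ \text{ for all }i,\qquad d(g_io,g_jo)\le|g_j|+\varepsilon|g_i|\ \text{ for all }i<j.$$
*Then $\mathbb P(\Omega)\le1/2$.*

*Proof.* Put $\lambda=k\varepsilon/(16r)$. For $0\le j\le k$ define the random function
$$\Phi_j(z)=\lambda\,d(o,z)^2+\sum_{i\le j}f_{g_i}(z).$$
It attains its minimum $m_j\le\Phi_j(o)=0$ at a point $z_j$ with $d(o,z_j)\le j/\lambda$. Applying (1) along $[z_j,z]$ and letting $\tau\to0$ gives
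$$\Phi_j(z)\ge m_j+\lambda\,d(z,z_j)^2\qquad\text{for all }z\in X.$$
In particular $z_j$ is unique, so it is a function of $g_1,\dots,g_j$. The random variables $m_j$ and $f_{g_j}(z_{j-1})$ are bounded.

*A lower bound on $\mathbb E\,m_k$.* We use the "follow the regularized leader" estimate from online convex optimization. For all $z$,
$$\begin{aligned}
\Phi_j(z)&\ge m_{j-1}+\lambda\,d(z,z_{j-1})^2+f_{g_j}(z_{j-1})-d(z,z_{j-1})\\
&\ge m_{j-1}+f_{g_j}(z_{j-1})-\frac1{4\lambda}.
\end{aligned}$$
The point $z_{j-1}$ is independent of $g_j$, so Lemma 1 gives $\mathbb Ef_{g_j}(z_{j-1})\ge-D$. Since $m_0=0$, it follows that
$$\mathbb E\,m_k\ge-k\Big(D+\frac{4r}{k\varepsilon}\Big).\tag{3}$$

*An upper bound on $m_k$ when $\Omega$ occurs.* Let $y_i\in[o,g_io]$ be at distance $r$ from $o$. For $i<j$, the comparison angle $\theta$ at $o$ between $g_io$ and $g_jo$ satisfies
$$\cos\theta\ge\frac{|g_i|^2+|g_j|^2-(|g_j|+\varepsilon|g_i|)^2}{2|g_i||g_j|}\ge-\varepsilon.$$
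By comparison, $d(y_i,y_j)^2\le2(1+\varepsilon)r^2$. Since $n/(n+1)=1-2\varepsilon$, Jung's theorem gives a point $z$ with
$$d(z,y_i)^2\le(1-2\varepsilon)(1+\varepsilon)r^2\le(1-\varepsilon/2)^2r^2\qquad\text{for all }i.$$
Then $d(o,z)\le2r$, and $f_{g_i}(z)\le d(z,y_i)-r\le-\varepsilon r/2$ for all $i$. Hence on $\Omega$,
$$m_k\le\Phi_k(z)\le4\lambda r^2-\frac{k\varepsilon r}2=-\frac{k\varepsilon r}4.$$

As $m_k\le0$ everywhere, $\mathbb E\,m_k\le-\mathbb P(\Omega)\,k\varepsilon r/4$. Comparing with (3),
$$\mathbb P(\Omega)\le\frac{4D}{\varepsilon r}+\frac{16}{k\varepsilon^2}\le\frac\varepsilon2+\frac14\le\frac12.\qquad∎$$

**Proof of Theorem A.** Take $o=x$ and
$$s_i=Q^{k-i}\Big(h+\frac{k^2}r\Big),\qquad 1\le i\le k.$$
Let $g_1,\dots,g_k$ be independent with laws $\mu_{s_1},\dots,\mu_{s_k}$. For each pair $i<j$, the event of Lemma 2 for $(g_i,g_j)$ has probability at most $1/(4k^2)$. The union of these events therefore has probability at most $1/8$. Together with Lemma 3, this gives
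$$\mathbb P\big(|g_i|>r\text{ for all }i\big)\le\frac58.$$
So $\mu_{s_i}(\Sigma_r(o))\ge1/(4k)$ for some $i$. For this $i$,
$$\beta(2r)e^{-2s_ir}\le P(s_i)\le4k\,\beta(r).$$
We have proved that
$$\beta(2r)\le4k\,e^{2Q^k(hr+k^2)}\beta(r)\qquad\text{for every }r\ge\kappa_nD.$$
Apply this at the radii $r,2r,\dots,2^{m-1}r$, where $m=\lceil\log_2(R/r)\rceil\le\log_2(2R/r)$. These radii sum to at most $2R$. The theorem follows with $C_n=4k^2Q^k$. ∎

## 3. Packing

**Lemma 4.** *In the setting of Theorem A, suppose $\operatorname{Ent}(X)D\le H$. For $t\ge0$, the number of points in a closed ball of radius $tD$ with mutual distances greater than $2(\kappa_n+1)D$ is bounded in terms of $n,H,t$.*

*Proof.* Let $y_1,\dots,y_m\in\overline B(x,tD)$ be such points. Choose $\gamma_i$ with $d(\gamma_ix,y_i)\le D$. The sets $\gamma_i\Sigma_{\kappa_nD}(x)$ are disjoint and lie in $\Sigma_{(t+\kappa_n+1)D}(x)$. Thus
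$$m\le\frac{\beta_x((t+\kappa_n+1)D)}{\beta_x(\kappa_nD)},$$
and Theorem A bounds this ratio. ∎

**Proof of Theorem B.** Lemma 4 gives (1)$\Rightarrow$(2), with $r_0=(\kappa_n+1)D$.

The other implications are known. A geodesically complete $(P_0,r_0)$-packed CAT(0) space has dimension at most $P_0/2$ and entropy at most $\log(1+P_0)/r_0$. Its packing numbers at all scales, and the volumes of its balls, are bounded in terms of $P_0$, $r_0$ and the radii involved. See [CS1] and the summary in [CS3, Proposition 2.3]. This gives (2)$\Rightarrow$(1). With Gromov's precompactness criterion it also gives (2)$\Leftrightarrow$(3). ∎

## 4. Short elements and the proof of Theorem D

We use the following known facts about a geometric action of codiameter at most $D$.

**(F1)** The group $\Gamma$ is presented by the generators $\Sigma_{3D}(x)$ and the relations $u\cdot v=w$ that hold among them. This is [BH, Theorem I.8.10], applied to an open ball of radius slightly larger than $3D/2$.

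**(F2)** If $S$ is a finite nonempty symmetric subset of a group and $|S^2|\le K|S|$, then $S$ is covered by at most $N_0(K)$ left cosets of a finitely generated virtually nilpotent subgroup [BGT, Corollary 1.7].

**(F3)** A finitely generated virtually nilpotent subgroup of $\Gamma$ is virtually abelian and acts cocompactly on an invariant flat $E$, possibly a point [BH, II.7.8 and II.7.2]. By Bieberbach's theorem, the subgroup acting on $E$ by translations has index bounded in terms of $\dim E$.

**(F4)** The flats at finite Hausdorff distance from a flat $E$ are the slices $E\times\{y\}$ of a closed convex subset $E\times Y\subset X$ [KL, §2.3.3]. An isometry of $E\times Y$ that permutes these slices is a product of isometries of the factors [BH, I.5.3(4)].

We also note that if $X$ is geodesically complete and lies within bounded distance of a closed convex set $Z$, then $Z=X$. Indeed, suppose $x\notin Z$, and extend a geodesic from a point of $Z$ through $x$. The convex function $d(\cdot,Z)$ is unbounded along this ray.

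Call $(G,E)$ a *flat pair* if $G\le\Gamma$ is virtually abelian, preserves the flat $E$, and acts on it cocompactly by translations. The kernel of this action is finite. Since $\Sigma_r(x)^2\subset\Sigma_{2r}(x)$, facts (F2) and (F3) give:

**(F5)** If $\dim X\le n$ and $\beta_x(2r)\le K\beta_x(r)$, there is a flat pair $(G,E)$ such that $\Sigma_r(x)$ meets at most $N_1(K,n)$ left cosets of $G$.

**Lemma 5.** *Suppose $\Sigma_R(o)$ meets at most $N$ left cosets of a subgroup $G$, where $N$ is an integer. Let $T\subset\Sigma_\eta(y)$, and let $\gamma\in\Gamma$ satisfy*
$$d(o,\gamma o)+2d(o,y)+N\eta\le R.$$
*Then $\langle T\rangle\cap\gamma G\gamma^{-1}$ has index at most $N$ in $\langle T\rangle$.*

*Proof.* We may assume that $T$ is symmetric and contains $1$. For $0\le j\le N$ we have $T^j\gamma\subset\Sigma_R(o)$. So the increasing subsets $T^j\gamma G$ of $\Gamma/G$ have at most $N$ elements, and two consecutive ones coincide. Their common value is the whole $\langle T\rangle$-orbit of $\gamma G$. ∎

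**Proof of Theorem D(1).** Put
$$N=N_1(4^{C_n}e^{2C_n},n),\qquad t=\max(\kappa_n,3N),\qquad \delta_n=1/t.$$
Suppose $\operatorname{Ent}(X)D\le\delta_n$, and let $r=tD$. Theorem A gives $\beta_x(2r)\le4^{C_n}e^{2C_n}\beta_x(r)$. Let $(G,E)$ be the flat pair from (F5). Apply Lemma 5 with $o=y=x$, $\gamma=1$ and $T=\Sigma_{3D}(x)$. It gives $[\Gamma:G]\le N$, so $\Gamma$ is virtually abelian. Moreover $G$ acts cocompactly on $X$, so $X$ lies within bounded distance of $E$. If $X$ is geodesically complete, then $X=E$. ∎

### Reduced bases

Let $e_1,\dots,e_m$, with $m\le n$, be a basis of a Euclidean lattice $\Lambda$. Let $e_1^*,\dots,e_m^*$ be its Gram–Schmidt orthogonalization, and put $V_j=\operatorname{span}(e_1,\dots,e_j)$. Call the basis *reduced* if
$$e_j=e_j^*+\sum_{i<j}u_{ij}e_i^*\quad\text{with }|u_{ij}|\le\tfrac12,\qquad\text{and}\qquad\|e_j^*\|\le2\|e_{j+1}^*\|.$$
Every lattice has a reduced basis; see for instance [LLL]. For such a basis,
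$$\|e_i\|\le2^n\|e_j^*\|\quad(i\le j),\qquad\qquad\|v\|\ge2^{-n}\|e^*_{j+1}\|\quad(v\in\Lambda\setminus V_j).\tag{4}$$
The first inequality follows by summing a geometric series. For the second, note that $\|v\|\ge\|e_p^*\|$, where $p>j$ is the index of the last nonzero coordinate of $v$.

### Sequences of actions

From here to the end of Section 5, we consider a sequence of geometric actions of dimension at most $n$, codiameter at most $1$ and entropy at most $H$. We suppress the index of the sequence. "Bounded" means bounded along the sequence, and we discard finitely many terms when needed.

**Proposition 6.** *After passing to a subsequence, there are flat pairs $(G,E)$ of a fixed dimension $l$, points $o\in E$, and an integer-valued function $N(R)$ independent of the term, such that:*

* *(P1) for every $R$, the set $\Sigma_R(o)$ meets at most $N(R)$ left cosets of $G$;*
* *(P2) the translation lattice of $G$ has a reduced basis $e_1,\dots,e_l$ whose lengths tend to $0$.*

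*Proof.* Write $\kappa=\kappa_n$ and choose any $x\in X$. By Theorem A and (F5), there are flat pairs $(G',E')$ such that $\Sigma_\kappa(x)$ meets at most a bounded number $N_1$ of cosets of $G'$. One of these cosets contains at least $\beta_x(\kappa)/N_1$ elements of $\Sigma_\kappa(x)$. Hence the set $U=G'\cap\Sigma_{2\kappa}(x)$ satisfies
$$|U|\ge\beta_x(\kappa)/N_1.$$

Let $o$ be the projection of $x$ to $E'$. The projection is $G'$-equivariant and $1$-Lipschitz, so $U\subset\Sigma_{2\kappa}(o)$. If $\gamma_1,\dots,\gamma_p\in\Sigma_R(o)$ lie in distinct cosets of $G'$, the sets $\gamma_iU$ are disjoint. Since $o$ lies within distance $1$ of $\Gamma x$,
$$p\,\beta_x(\kappa)/N_1\le\beta_o(R+2\kappa)\le\beta_x(R+2\kappa+2).$$
By Theorem A, $p$ is bounded for each $R$. So $G'$ satisfies (P1).

Choose a reduced basis $e_1,\dots,e_m$ of the translation lattice of $G'$. Pass to a subsequence along which $m$ is constant and each $\|e_j^*\|$ converges in $[0,\infty]$. Let $l$ be the last index for which the limit is $0$, with $l=0$ if there is none. Then there is a constant $c>0$ with $\|e_j^*\|\ge c$ for all $j>l$.

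Let $G\le G'$ be the preimage of $\mathbb Ze_1+\dots+\mathbb Ze_l$, and let $E=o+V_l\subset E'$. Property (P2) follows from (4).

Consider a lattice vector $\sum t_je_j$ of length at most $2R$. Once $t_m,\dots,t_{j+1}$ are chosen, with $j>l$, its component along $e_j^*$ leaves at most $4R/c+1$ choices for $t_j$. So $G'\cap\Sigma_{2R}(o)$ meets at most $(4R/c+1)^n$ cosets of $G$. For $\gamma\in\Sigma_R(o)$ we have
$$\gamma G'\cap\Sigma_R(o)\subset\gamma\big(G'\cap\Sigma_{2R}(o)\big).$$
Hence (P1) passes from $G'$ to $G$. ∎

From now on we write $\Sigma_R=\Sigma_R(o)$.

**Lemma 7.** *Suppose the flat pairs $(G,E)$ satisfy (P1) and (P2). Then, for all but finitely many terms,*
$$[G:G\cap\gamma G\gamma^{-1}]\le N(4)\qquad\text{for all }\gamma\in\Sigma_3.\tag{5}$$
*Moreover, $\Gamma$ preserves the set $E\times Y$ of (F4), and the action of $G$ on $E$ extends to a homomorphism $\rho:\Gamma\to\operatorname{Isom}(E)$.*

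*Proof.* The group $G$ is generated by the kernel of its action on $E$ together with lifts of $e_1,\dots,e_l$. By (P2), these generators eventually move $o$ by at most $1/N(4)$. Lemma 5 with $y=o$ and $R=4$ gives (5).

Applying (5) to both $\gamma$ and $\gamma^{-1}$, we see that $G\cap\gamma G\gamma^{-1}$ acts cocompactly on both $E$ and $\gamma E$. So these flats are at finite Hausdorff distance. As $\Sigma_3$ generates $\Gamma$, the same holds for every $\gamma\in\Gamma$. Thus $\Gamma$ permutes the slices of $E\times Y$. Let $\rho$ be its action on the first factor. ∎

**Proof of Theorem D(2).** Rescale so that $D=1$. Suppose that no constant $\sigma$ works. Then there is a sequence of counterexamples with elements $g$ of infinite order and points $y$ such that $d(y,gy)\to0$. Apply Proposition 6. After conjugating $g$, we may assume $d(o,y)\le1$.

Lemma 5, with $R=3$ and $\gamma=1$, shows that eventually $\langle g\rangle\cap G$ has finite index in $\langle g\rangle$. So $G$ is infinite and $l\ge1$. The set $E\times Y$ is $\Gamma$-invariant by Lemma 7. It is therefore $1$-dense, and it equals $X$ if $X$ is geodesically complete. This contradicts the choice of the sequence. ∎

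## 5. Proof of Theorem C

Suppose there is a sequence of pairwise non-isomorphic groups satisfying the hypotheses. Rescale so that the codiameters are at most $1$ and the entropies at most $H$. Apply Proposition 6 and Lemma 7. We will show that the groups have presentations of bounded size, which is a contradiction.

Let $W=G\cap\ker\rho$. This is the finite kernel of the action of $G$ on $E$.

### Step 1. The order of $W$ is bounded

In case (a) this is part of the hypothesis. In case (b) we maximize the least displacement, as is usual in the study of thin actions; compare [CS2].

Assume $W\neq1$. The function
$$y\longmapsto\min\{d(y,gy):g\in\ker\rho,\ g\ne1\}$$
is continuous and $\Gamma$-invariant. It is positive at a point with trivial stabilizer. So it attains a maximum $\eta>0$ at some point $y$ with $d(o,y)\le1$.

We claim that $\eta>1/N(3)$. Suppose not, and let $T=\{g\in\ker\rho:d(y,gy)=\eta\}$. By Lemma 5, the subgroup $\langle T\rangle\cap G$ has finite index in $\langle T\rangle$. This subgroup lies in $W$. Hence $\langle T\rangle$ is finite, and it fixes a point $z\neq y$.

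Extend $[z,y]$ slightly beyond $y$. For $g\in T$, the displacement of $g$ is convex along this geodesic and vanishes at $z$, so it becomes greater than $\eta$ beyond $y$. By properness, there is $\eta'>\eta$ such that all other nontrivial elements of $\ker\rho$ move $y$ by at least $\eta'$. Their displacements stay above $\eta$ near $y$. This contradicts the maximality of $\eta$ and proves the claim.

Put $t=2(\kappa_n+1)N(3)$. The group $W$ fixes $o$, so $y\ne o$. Extend $[o,y]$ to a point $y'$ with $d(o,y')=t\,d(o,y)$. By convexity, every nontrivial element of $W$ moves $y'$ by at least $t\eta>2(\kappa_n+1)$. The orbit $Wy'$ lies in $\overline B(o,t)$, so Lemma 4 bounds $|W|$.

### Step 2. Replacing $G$ by a free abelian group

Fix a bound for $|W|$ and let $p$ be its factorial. Choose $g_j\in G$ translating $E$ by $e_j$.

The elements $u_j=g_j^p$ centralize $W$. Their commutators lie in $W$, so $[u_i^p,u_j]=[u_i,u_j]^p=1$. Hence the elements $a_j=g_j^{p^2}$ commute. They form a basis of a free abelian group $A$ of bounded index in $G$, and their translation vectors $p^2e_j$ again form a reduced basis.

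Thus $(A,E)$ satisfies (P1) and (P2) after we enlarge the function $N$, and (5) holds for $A$. We rename the translation vector of $a_j$ as $e_j$, and write $\Lambda$ for the lattice these vectors generate. We use affine coordinates on $E$ with origin $o$ and basis $e_1,\dots,e_l$.

Let $F$ be a set of representatives of the left cosets of $A$ that meet $\Sigma_3$. Then $|F|\le N(3)$. Replacing $f$ by $fa$, with $a\in A$, translates the point $\rho(f)^{-1}o$ by a lattice vector. So we can choose $F$ such that $1\in F$ and every $\rho(f)^{-1}o$ has coordinates in $[0,1)$.

Put $q=N(4)!$. Since $F\subset\Sigma_3A$ and $A$ is abelian, (5) gives
$$fa^qf^{-1}\in A\quad\text{and}\quad f^{-1}a^qf\in A\qquad(f\in F,\ a\in A).\tag{6}$$

### Step 3. The affine maps $\rho(f)^{\pm1}$ have bounded coefficients

By the choice of $F$, it suffices to bound their linear parts. Let $O$ be one of these. It is orthogonal, and $qO\Lambda\subset\Lambda$ by (6).

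Call an index $j<l$ a *gap* if $\|e^*_{j+1}\|>4^nq\|e_j^*\|$. If $j$ is a gap and $i\le j$, then (4) shows that the lattice vector $qOe_i$ is too short to lie outside $V_j$. So $O$ preserves $V_j$, and therefore also $V_j^\perp$.

The entries of $O$ in the basis $(e_j^*)$ are
$$\frac{\langle Oe_j^*,e_i^*\rangle}{\|e_i^*\|^2}.$$
Such an entry vanishes if a gap separates $i$ from $j$. Otherwise its absolute value is at most $\|e_j^*\|/\|e_i^*\|\le(4^nq)^n$. The change of basis between $(e_j^*)$ and $(e_j)$ is unitriangular with bounded entries. Hence $O$ has bounded entries in the basis $(e_j)$.

### Step 4. A presentation of bounded size

Take generators $\tilde a_1,\dots,\tilde a_l$ and $\tilde f$ for $f\in F$. For $a=a_1^{t_1}\cdots a_l^{t_l}\in A$, write $[a]=\tilde a_1^{t_1}\cdots\tilde a_l^{t_l}$. Let $\widetilde\Gamma$ be the group defined by the following relations.

* **(R1)** The $\tilde a_j$ commute.
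* **(R2)** $\tilde f^{-1}\tilde a_j^q\tilde f=[f^{-1}a_j^qf]$ for all $f\in F$ and all $j$.
* **(R3)** $\tilde f_1[a]\tilde f_2=\tilde f_3[a']$ whenever $f_1af_2=f_3a'$ in $\Gamma$, where $f_i\in F$, $a,a'\in A$, and all exponents of $a$ lie in $[0,q)$.

Note that (R3) forces $\tilde1=1$.

The numbers of generators and relations are bounded. The exponents of an element $c\in A$ are the coordinates of $\rho(c)o$. By Step 3, they are bounded for $c=f^{-1}a_j^qf$ and for $c=a'=f_3^{-1}f_1af_2$. So the relations have bounded length.

It remains to show that the natural map $\pi:\widetilde\Gamma\to\Gamma$ is an isomorphism. Define $\theta:FA\to\widetilde\Gamma$ by $\theta(fa)=\tilde f[a]$. We claim that
$$\theta(u)\theta(v)=\theta(uv)\qquad\text{whenever }u,v,uv\in FA.$$
Write $u=f_1ac^q$ and $v=f_2c'$, where $a,c,c'\in A$ and the exponents of $a$ lie in $[0,q)$. Then
$$uv=f_1af_2\,(f_2^{-1}c^qf_2)\,c'.$$
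Since $uv\in FA$, (6) shows that $f_1af_2=f_3a'$ for some $f_3\in F$ and $a'\in A$. The relations now give
$$\theta(u)\theta(v)=\tilde f_1[a]\tilde f_2\,[f_2^{-1}c^qf_2]\,[c']=\tilde f_3\,[a'(f_2^{-1}c^qf_2)c']=\theta(uv).$$

We have $\Sigma_3\subset FA$. By (F1), the restriction $\theta|_{\Sigma_3}$ therefore extends to a homomorphism $\Theta:\Gamma\to\widetilde\Gamma$, and $\pi\Theta=\mathrm{id}$.

By (P2), the elements $a_j$ eventually lie in $\Sigma_3$, so the image of $\Theta$ contains every $\tilde a_j$. Each coset $fA$ with $f\in F$ meets $\Sigma_3$, so the image also contains every $\tilde f$. Thus $\Theta$ is onto, and $\pi$ is an isomorphism.

There are only finitely many presentations of bounded size. This contradicts the choice of the sequence and proves Theorem C. ∎

## 6. Proof of Corollary E

A manifold $M\in\mathcal M(n,H)$ is aspherical and has torsion-free fundamental group. Its universal cover is a geodesically complete CAT(0) space of dimension $n$. Theorem C gives finitely many fundamental groups, and hence finitely many homotopy types.

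For $n\ge5$, homotopy equivalent closed nonpositively curved manifolds are homeomorphic [FJ], and a closed topological manifold has finitely many smooth structures up to diffeomorphism [KS]. For $n\le3$, a closed aspherical manifold is determined up to diffeomorphism by its fundamental group. In dimension $3$ this is a consequence of geometrization; see [AFW, Chapter 2], and [He] for the non-orientable case. This proves (1).

By Theorem B, the universal covers are uniformly packed. The bounds quoted in its proof control the packing numbers and the volume of a closed unit ball. Such a ball maps onto $M$, which proves (2).

The injectivity radius of $M$ is half the least displacement of a nontrivial deck transformation. So (3) follows from Theorem D(2). Part (4) is Theorem D(1). ∎
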